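\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fX}{\mathfrak X}
\newcommand{\be}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\ub}{\bar u}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Multi-lump capillary-gravity waves]{Multi-lump solutions with prescribed radiation to the 3-D capillary-gravity waves}
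\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study three-dimensional water waves over a flat bottom with Bond number larger than $1/3$. Given any finite number of small fully localized solitary waves (lumps) with distinct velocities, and a linear wave of any size in a dense class, we construct a smooth solution on a half line $[T,\infty)$ which converges to their sum in every Sobolev norm. Under a nonresonance condition on the linear wave, the result holds for any positive surface tension and for subcritical solitary waves of any amplitude which are nondegenerate local minimizers of the energy at fixed momentum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General setting}
Our goal is to show that the large time behavior predicted by the KP-I equation, in which several localized waves separate from each other and from a dispersing remainder, occurs in the full water wave system. We consider the irrotational flow of an ideal fluid in $\{-1<z<\zeta(t,x)\}$, $x\in\R^2$. The depth and gravity are normalized to one, and $\al>0$ is the Bond number. Let $\phi$ be the velocity potential, which is harmonic with $\p_z\phi=0$ on the bottom. Set $\psi=\phi|_{z=\zeta}$ and $G(\zeta)\psi=(\p_z\phi-\na\zeta\cdot\na\phi)|_{z=\zeta}$, where $\na=\na_x$. Then $U=(\zeta,\psi)$ solves
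\begin{equation}\label{WW}
\left\{\begin{aligned}
&\p_t\zeta=G(\zeta)\psi,\\
&\p_t\psi+\zeta+\frac12|\na\psi|^2-\frac{(G(\zeta)\psi+\na\zeta\cdot\na\psi)^2}{2(1+|\na\zeta|^2)}
=\al\na\cdot\frac{\na\zeta}{\sqrt{1+|\na\zeta|^2}}.
\end{aligned}\right.
\end{equation}
The conserved energy and momentum are
\[
\mathcal H=\int\Big(\frac12\psi G(\zeta)\psi+\frac12\zeta^2+\al\big(\sqrt{1+|\na\zeta|^2}-1\big)\Big)dx,\qquad
\cP=\int\zeta\na\psi\,dx .
\]

For weakly transverse long waves, Alvarez-Samaniego and Lannes \cite{AL} proved existence on the KP time scale and justified the KP approximation without surface tension. Ming, Zhang and Zhang \cite{MZZ1,MZZ2} did so with surface tension, and their work is our starting point. For $\al>1/3$ the limit equation is KP-I. It has explicit solutions which split into $N$ localized waves, called lumps, as $t\to\infty$ \cite{MZBIM}. An approximation theorem on a bounded interval of KP time cannot decide whether \eqref{WW} has such solutions.

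Two kinds of finite energy waves have been followed for infinite time in three dimensions. Small dispersing solutions were obtained in infinite depth by Germain, Masmoudi and Shatah \cite{GMS}, Wu \cite{Wu}, and Deng, Ionescu, Pausader and Pusateri \cite{DIPP}. Wang \cite{W1,W2} treated a flat bottom with gravity alone or surface tension alone. Single solitary waves for $\al>1/3$ were found by Groves and Sun \cite{GS} and by Buffoni, Groves, Sun and Wahl\'en \cite{BGSW}. Gui, Lai, Liu, Wei and Yang \cite{G1,G2} constructed waves close to the KP-I lump and proved their conditional orbital stability; see also \cite{GW}.

Multi-solitons of non-integrable equations go back to Merle \cite{Me} and Martel \cite{Ma}, and C\^ote \cite{Co} added a prescribed linear wave for generalized KdV equations. The result closest to ours is due to Ming, Rousset and Tzvetkov \cite{MRT}, who constructed multi-solitons of the two-dimensional capillary-gravity system. Their solitary waves interact exponentially weakly. Algebraic interactions have been treated for semilinear equations by Krieger, Martel and Rapha\"el \cite{KMR}, Martel and Merle \cite{MM}, and Kadar \cite{Ka}. Here the system is quasilinear, the lumps decay only like $|x|^{-2}$, and linear waves decay at the non-integrable rate $t^{-1}$.

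\subsection{Asymptotic states and main results}
The dispersion relation and the least phase speed are
\[
\om(\xi)=\big((1+\al|\xi|^2)|\xi|\tanh|\xi|\big)^{1/2},\qquad c_*=\inf_{\xi\ne0}\om(\xi)/|\xi| .
\]

\begin{defi}
Let $\fX^s$ be the space of pairs $U=(\zeta,\psi)$, with $\psi$ taken modulo constants, for which $|U|_{\fX^s}=|\zeta|_{H^{s+1}}+|\na\psi|_{H^{s-1/2}}$ is finite. Let $\fX^\infty=\bigcap_s\fX^s$. A \emph{solitary wave} with velocity $c\in\R^2$ is a nonzero $Q\in\fX^\infty$ with $\inf\zeta>-1$ such that $Q(x-ct)$ solves \eqref{WW}. A \emph{linear wave} is a function
\begin{equation}\label{UL}
U_L=\operatorname{Re}\int e^{i(x\cdot\xi-t\om(\xi))}\Big(1,\frac{1+\al|\xi|^2}{i\om(\xi)}\Big)\mathfrak a(\xi)\,d\xi,\qquad \mathfrak a\in C_c^\infty(\R^2\setminus\{0\}).
\end{equation}
\end{defi}

Linear waves solve \eqref{WW} linearized at rest, and their initial data are dense in every $\fX^s$. Suppose that $\beta=\al-1/3>0$. For $c=(\sqrt{1-\eps},0)$ with $\eps>0$ small, Proposition \ref{p:lump} provides a solitary wave $Q_c$ with elevation $\eps(\eta+o(1))(\sqrt\eps x_1,\eps x_2)$, where
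\begin{equation}\label{eta}
\eta(y)=-8\beta\,\frac{3\beta-y_1^2+y_2^2}{(3\beta+y_1^2+y_2^2)^2}
\end{equation}
is the KP-I lump. For other directions of $c$ we define $Q_c$ by rotation.

\begin{thm}\label{t1}
Let $\al>1/3$. There is $\eps_0>0$ with the following property. Let $N\ge0$, let $c_1,\dots,c_N\in\R^2$ be distinct with $0<1-|c_j|^2<\eps_0$, and put $Q_j=Q_{c_j}$. Let $x_1^0,\dots,x_N^0\in\R^2$, and let $U_L$ be any linear wave. Then \eqref{WW} has a solution $U\in C^\infty([T,\infty);\fX^\infty)$, for some $T\geq 1$, such that $\inf(1+\zeta)>0$ and, for all $s\ge0$ and $\delta>0$,
\begin{equation}\label{main}
\Big|U(t)-\sum_{j=1}^NQ_j(\cdot-c_jt-x_j^0)-U_L(t)\Big|_{\fX^s}\le C_{s,\delta}\,t^{-1+\delta}.
\end{equation}
\end{thm}

The smallness of the lumps is used only to verify the following condition, of Grillakis--Shatah--Strauss type \cite{GSS}.

\begin{defi}\label{d:stable}
A solitary wave $Q$ with velocity $c$ is \emph{stable} if $|c|<c_*$ and the Hessian $\fh$ of $\mathcal H-c\cdot\cP$ at $Q$, viewed as a form on $\fX^0$, satisfies:
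\begin{itemize}
\item[(S1)] $\ker\fh$ is spanned by $\p_1Q$ and $\p_2Q$;
\item[(S2)] $\fh(v,v)>0$ whenever $\cP'(Q)v=0$ and $v\notin\ker\fh$.
\end{itemize}
\end{defi}

\begin{thm}[Arbitrary amplitude]\label{t2}
Let $\al>0$, and let $Q_1,\dots,Q_N$ be stable solitary waves with distinct velocities $c_j$. Let $U_L$ be a linear wave such that $\na\om$ is a diffeomorphism on a neighborhood of $\supp\mathfrak a$, and
\begin{equation}\label{nonres}
\na\om(\xi)\ne c_j,\qquad \om(m\xi)\ne m\om(\xi)\qquad(\xi\in\supp\mathfrak a,\ 1\le j\le N,\ m=2,3,\dots).
\end{equation}
Then the conclusion of Theorem \ref{t1} holds for all $x_1^0,\dots,x_N^0$.
\end{thm}

\begin{rmk}
Taking $U_L=0$ gives pure multi-lumps. To our knowledge, no finite energy solution of the 3-D water wave system was known to converge to a sum of two solitary waves, or to a solitary wave plus nonzero radiation. There is no restriction on the size of $U_L$ or on the directions of the $c_j$.
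\end{rmk}

\begin{rmk}
The theorems construct solutions with a given asymptotic state. They do not say that every solution has such a state. The time $T$ depends on all the data, and we claim no uniformity as $|c_j|\to1$.
\end{rmk}

\subsection{Scheme of the proof, organization and notations}
In Section 2 we keep the potential on the flat strip as an unknown, in the spirit of Luke's variational principle \cite{Lu}. The nonlinearity then becomes a pointwise function on a Hilbert space, so no symbolic calculus for $G(\zeta)$ is needed. Section 3 contains coercivity and decay estimates, and Section 4 shows that small lumps are stable. In Section 5 we construct an approximate solution with error $O(t^{-\infty})$. In Section 6 we prove that the linearized flow around it grows at most polynomially. The theorems are proved in Section 7, with the help of a lemma on $\om$ given in the appendix.

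Several ideas are borrowed. Solving backwards from large times comes from \cite{Me,Ma}, and a momentum with slowly varying velocity is used in \cite{MM}. Approximations of arbitrary order appear in \cite{KMR,MRT}, and alternating inner and outer corrections in \cite{Ka}. Time derivatives were used to handle surface tension in \cite{RT,MRT}.

We write $|\cdot|_p$ and $(\cdot,\cdot)$ for the norm of $L^p(\R^2)$ and the product of $L^2(\R^2)$, also for Hilbert-valued functions. Fourier multipliers are identified with their symbols. We set
\[
[f]_n=\sum_{|\gamma|\le n}|\p_{t,x}^\gamma f(t)|_2 .
\]
The notation $f=O_p(t^{-a})$ means that $f$ and \emph{each} of its space-time derivatives has $L^p_x$ norm $O(t^{-a})$. The letter $\kappa$ denotes small positive constants.

\section{Preliminaries}

\subsection{The system on the flat strip}
Let $\mathcal S=\R^2\times(-1,0)$ and $\Phi(x,z)=\phi(x,z+(1+z)\zeta(x))$. We take $u=(\zeta,\Phi)$ as the unknown, without requiring in advance that $\phi$ be harmonic. Its components are denoted by $\zeta_u,\Phi_u$, and $\psi_u=\Phi_u|_{z=0}$. Potentials are taken modulo functions of time. We regard
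\[
Du=(\zeta,\sqrt\al\na\zeta,\na\Phi,\p_z\Phi)
\]
as a function of $x$ with values in $\HH=\R^3\times L^2(-1,0)^3$. Let $X^s$ be the space of $u$ with $Du\in H^s(\R^2;\HH)$, and let $\|u\|=|Du|_2$. By the trace theorem, $|(\zeta_u,\psi_u)|_{\fX^s}\ls|Du|_{H^s}$. The energy is $\int h(Du)\,dx$, where
\begin{equation}\label{h}
\begin{gathered}
h=\frac{\zeta^2}2+\al\big(\sqrt{1+|\na\zeta|^2}-1\big)+\frac12\int_{-1}^0\Big((1+\zeta)|\mathbf v|^2+\frac{(\p_z\Phi)^2}{1+\zeta}\Big)dz,\\
\mathbf v=\na\Phi-\frac{1+z}{1+\zeta}\,\na\zeta\,\p_z\Phi .
\end{gathered}
\end{equation}
The function $h$ is smooth on $\{\zeta>-1\}\subset\HH$. Its derivatives are bounded on bounded sets where $1+\zeta\ge\kappa$. Since $h'(0)=0$ and $h''(0)=1$, the map $\cN(q)=h'(q)-q$ vanishes to second order at $0$.

A \emph{test function} is a smooth $v$, compactly supported in $x$, with $\int\zeta_v=0$. Test functions are dense in $X^0$. On them we define the functionals
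\[
\langle Ju,v\rangle=\int(\zeta_u\psi_v-\psi_u\zeta_v)\,dx,\qquad\langle D^*f,v\rangle=(f,Dv).
\]
Then \eqref{WW} is equivalent to
\begin{equation}\label{eq}
J\p_tu=D^*h'(Du).
\end{equation}
Indeed, testing with $(0,\Phi_v)$ gives Laplace's equation, the bottom condition and $\p_t\zeta=G(\zeta)\psi$. Thus $\Phi$ minimizes the energy for the given $(\zeta,\psi)$. Testing with $(\zeta_v,0)$ then gives $\p_t\psi=-\delta\mathcal H/\delta\zeta$ up to a function of time, which is the second equation of \eqref{WW}.

For a vector field $\chi$ on $\R^2$ set $L_\chi u=(\na\cdot(\chi\zeta),\chi\cdot\na\Phi)$. Since $\psi=\int_{-1}^0(\Phi+(1+z)\p_z\Phi)dz$, we have
\[
\int\zeta\chi\cdot\na\psi=\int_{\mathcal S}\big(\zeta\chi\cdot\na\Phi-(1+z)\na\cdot(\chi\zeta)\p_z\Phi\big)=\frac12(P_\chi Du,Du).
\]
Here $P_\chi(x)$ is a symmetric operator on $\HH$ which is linear in $(\chi,\na\cdot\chi)(x)$. We write $P_1,P_2$ for the two coordinate vector fields. Integration by parts gives
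\begin{equation}\label{JL}
JL_\chi=-D^*P_\chi D .
\end{equation}

We identify a solitary wave $Q$ with its extension to $\mathcal S$, which is smooth up to the boundary by elliptic regularity \cite[Chapter 2]{La}. Put $q=DQ$ and $V=\cN'(q)$. Then $D^*(h'(q)-P_cq)=0$. Consider on $X^0$ the form
\[
\fh(v,v)=((1-P_c+V)Dv,Dv).
\]
It is coercive on the subspace $\{\zeta_v=\psi_v=0\}$. The $\fh$-orthogonal complement of this subspace consists of the variations which keep $\phi$ harmonic, and there $\fh$ is the Hessian of Definition \ref{d:stable}. Hence (S1) and (S2) may equivalently be read on $X^0$, with $\cP_i'(Q)v=(P_iq,Dv)$.

\subsection{The operator at rest}
Let $k=|\xi|>0$ and
\[
r_\pm(\xi)=\frac1{\sqrt2}\Big(\frac1{\sqrt{1+\al k^2}},\ \frac{\mp i}{\sqrt{k\tanh k}}\,\frac{\cosh k(1+z)}{\cosh k}\Big).
\]
Then $r_\pm e^{i(x\cdot\xi\mp t\om)}$ is annihilated by $\cL=D^*D-J\p_t$. The vectors $D(\xi)r_\pm$ are orthonormal. Their orthogonal complement in the range of $D(\xi)$ is the image of $\{(0,\varphi):\varphi(0)=0\}$. Let $\Pi_\pm(\xi)$ and $\Pi_0(\xi)$ be the corresponding orthogonal projections.

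These are Mikhlin symbols, that is, $|\p^\gamma_\xi\Pi|\ls k^{-|\gamma|}$ for all $\gamma$. For $\Pi_\pm$ this follows from the formula. For $\Pi_0$ it follows by differentiating $D(D^*D)^{-1}D^*$, with $D$ restricted to the above subspace, because $D(\xi)$ is affine in $\xi$ and $|\p_\xi D(\xi)(0,\varphi)|\ls k^{-1}|D(\xi)(0,\varphi)|$.

Since $Jr_\pm=\pm i\om^{-1}D^*Dr_\pm$, we have
\begin{equation}\label{J}
J=D^*\mathcal JD,\qquad\mathcal J=i\om^{-1}(\Pi_+-\Pi_-).
\end{equation}
Thus $Jv=D^*f$ means $\mathcal JDv=(\Pi_++\Pi_-+\Pi_0)f$. As $\mathcal J(\xi)$ is skew-adjoint, for $v,w\in X^0$ and $f,g\in L^2$,
\begin{equation}\label{skew}
Jv=D^*f,\quad Jw=D^*g\quad\Longrightarrow\quad(f,Dw)+(g,Dv)=0 .
\end{equation}
By \eqref{JL}, the compression of $P_c$ to the range of $D$ is $\om^{-1}(c\cdot\xi)(\Pi_+-\Pi_-)$. For $|c|<c_*$, the equation $D^*((1-P_c)Dv+g)=0$ is therefore equivalent to $Dv=K_cg$, where $K_c$ is the self-adjoint Mikhlin multiplier
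\begin{equation}\label{K}
K_c=-\frac{\Pi_+}{1-c\cdot\xi/\om}-\frac{\Pi_-}{1+c\cdot\xi/\om}-\Pi_0 .
\end{equation}
In particular, the equation for solitary waves is $q=K_c\cN(q)$.

\subsection{Symbol classes}
For functions defined for large $t$, we write $f\in S^{a,b}$ and $f\in M^a$ if, respectively,
\[
|\p_t^l\p_y^\gamma f|\ls t^{\delta-a-l}\langle y\rangle^{\delta-b-|\gamma|},\qquad
|\p_t^l\p_y^\gamma f|\ls t^{\delta-a-l-|\gamma|}\langle y/t\rangle^{\delta-2-|\gamma|}
\]
for all $l,\gamma$ and all small $\delta>0$. Let $S^b$ be the time-independent elements of $S^{0,b}$, and $\Sigma^a$ the $y$-independent elements of $S^{a,0}$. Orders add under multiplication. The class $M^a$ is preserved by translations $y\mapsto y+ct+y^0+p(t)$ with $p\in\Sigma^1$. We shall often use that
\begin{equation}\label{incl}
M^a\subset S^{a,0}\cap S^{a-2,2},\qquad S^{a,2}\subset M^{a+2}\ \text{ in any region }|y|\ge\kappa t .
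\end{equation}
By a dyadic decomposition, symbols of order $-\sigma\in(-2,0)$ on $\R^2$ are exactly the functions with $\hat f\in L^1$ and $|\p^\gamma\hat f|\ls k^{\sigma-2-|\gamma|}\langle k\rangle^{-m}$ for all $\gamma,m$. Hence $S^{a,b}$, for $b=1,2$, and $M^a$ are characterized by
\begin{equation}\label{FT}
\begin{aligned}
|\p_t^l\p_\xi^\gamma\hat f|&\ls t^{\delta-a-l}k^{b-2-\delta-|\gamma|}\langle k\rangle^{-m},\\
|\p_t^l\p_\xi^\gamma\hat f|&\ls t^{2-a-\delta-l}k^{-2\delta-|\gamma|}\langle tk\rangle^{-m},
\end{aligned}
\end{equation}
respectively. Mikhlin multipliers preserve these classes.

\section{Elliptic estimates on the infinite strip}

\begin{lem}\label{l:gard}
Let $Q_1,\dots,Q_N$ be solitary waves. Assume that $\sup_{t,x}|\chi|<c_*$, and that $|\na\chi(t)|_\infty\to0$ and $|x_j(t)-x_l(t)|\to\infty$ for $j\ne l$ as $t\to\infty$. Put $A^0(t)=h''(\sum_jq_j(\cdot-x_j))-P_\chi$.
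\begin{itemize}
\item[(i)] For large $t$ and $v\in X^0$, $(A^0Dv,Dv)\ge\kappa\|v\|^2-C|\zeta_v|_2^2$.
\item[(ii)] If $t_m\to\infty$, $v_m$ is bounded in $X^0$ and $v_m(\cdot+x_j(t_m))\rightharpoonup0$ for each $j$, then $(A^0(t_m)Dv_m,Dv_m)\ge\kappa\|v_m\|^2-o(1)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Terms containing $\zeta_v$ undifferentiated are $O(|\zeta_v|_2\|v\|)$. By \eqref{h}, the others are the second variation of the area, which controls $|\na\zeta_v|_2^2$, and
\[
\int_{\mathcal S}\Big((1+\zeta)|\dot{\mathbf v}|^2+\frac{(\p_z\Phi_v)^2}{1+\zeta}\Big)+2\int_{\mathcal S}(1+z)(\chi-\mathbf v)\cdot\na\zeta_v\,\p_z\Phi_v .
\]
Here $\zeta,\mathbf v$ refer to the background, and $\dot{\mathbf v}=\na\Phi_v+O(|\na\zeta_v|+|\p_z\Phi_v|)$. The positive terms therefore control $\|v\|^2-|\zeta_v|_2^2$. In the last integral we subtract from $\Phi_v$ its vertical mean. The difference is $O(\|v\|)$ in $H^1(\mathcal S)\subset L^\infty_zH^{1/2}_x$. An integration by parts in $z$ bounds that integral by $C|\zeta_v|_{H^{1/2}}\|v\|$, and (i) follows by interpolation.

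(ii) Let $\Lambda=(1-\al\Delta)^{1/2}$. The definition of $c_*$ and the Dirichlet principle give $c_*|\Lambda^{-1}\na\psi_v|_2\le\|\na_{x,z}\Phi_v\|_{L^2(\mathcal S)}$. Hence, for large $t$,
\begin{equation}\label{flat}
|(P_\chi Dv,Dv)|\le2|\Lambda(\chi\zeta_v)|_2\,|\Lambda^{-1}\na\psi_v|_2\le(1-\kappa)\|v\|^2 .
\end{equation}
Take a smooth partition $\sum_{j=0}^N\vartheta_j^2=1$, where $\vartheta_j$, $j\ge1$, is a fixed cutoff centered at $x_j$ and equal to one on a ball of large radius $R$. Since $A^0$ acts pointwise, the form is the sum of its values on $\vartheta_jDv_m$. By the Poincar\'e inequality and Rellich's theorem, $v_m$ tends to zero in $L^2$ on bounded sets around each $x_j$, after a constant is subtracted from its potential. Therefore $\vartheta_jDv_m=Dv_m^j+o(1)$ in $L^2$ for $j\ge1$, with $|\zeta_{v_m^j}|_2\to0$. The function $1-\vartheta_0$ is a sum of cutoffs of the same kind, so also $\vartheta_0Dv_m=Dv_m^0+o(1)$ for some $v^0_m\in X^0$. We apply (i) for $j\ge1$. For $j=0$ we apply \eqref{flat}, since $A^0-(1-P_\chi)$ is small on $\supp\vartheta_0$ when $R$ is large.
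\end{proof}

\begin{prop}\label{p:ell}
Let $Q$ be a stable solitary wave. Then $q\in S^2$. For $g\in S^2$ with $(g,\na q)=0$, the equation $Dv=K_c(VDv+g)$ has a solution with $Dv\in S^2$ which depends linearly and continuously on $g$.
\end{prop}

\begin{proof}
A Mikhlin multiplier is bounded on $L^2$ and its kernel is $O(|y|^{-2})$. By Stein's theorem \cite{St}, such an operator is bounded on $L^2_\sigma=\langle y\rangle^{-\sigma}L^2$ for $0\le\sigma<1$. The proof uses only these two bounds, so it applies to Hilbert-valued functions. Let $Y^{m,\sigma}$ be the space of $f$ such that $\p^\gamma\Gamma f\in L^2_\sigma$ for all $\gamma$ and all products $\Gamma$ of at most $m$ fields $y_i\p_l$. Commutation with these fields preserves the Mikhlin class, so $K_c$ is bounded on $Y^{m,\sigma}$ for $0\le\sigma<1$. Moreover $Y^{m,\sigma+1}\subset Y^{m+1,\sigma}$, and Sobolev's inequality on dyadic annuli gives $S^2=\bigcap_{m,\,\sigma<1}Y^{m,\sigma}$.

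Write $\cN(q)=V_1q$, where $V_1(y)\to0$ at infinity. Then
\[
q=K_c(1_{|y|>R}V_1q)+K_c(1_{|y|\le R}V_1q).
\]
For large $R$ the first operator is a contraction on both $L^2$ and $L^2_\sigma$, so $q\in L^2_\sigma$. Interpolating with $H^\infty$, we get $q\in Y^{0,\sigma}$ for all $\sigma<1$. If $q\in Y^{m,\sigma}$ for all $\sigma<1$, then $\cN(q)\in Y^{m,2\sigma}\subset Y^{m+1,2\sigma-1}$. By induction, $q\in S^2$.

Lemma \ref{l:gard}(ii), with $N=1$, $x_1=0$ and $\chi=c$, shows that the essential spectrum of $\fh$ on $X^0$ lies in $[\kappa,\infty)$. By (S1), the equation $\fh(v,\cdot)=-D^*g$ has a unique solution orthogonal to $\na Q$. Lemma \ref{l:gard}(i) and difference quotients give $Dv\in H^\infty$. Multiplication by $V\in S^2$ maps $H^\infty$ to $Y^{0,\sigma}$, and $Y^{m,\sigma}$ to $Y^{m+1,\sigma}$. Hence $Dv\in S^2$, with bounds.
\end{proof}

Since $(P_iq,\na q)=0$, we obtain $\Lambda_1,\Lambda_2$ with $D\Lambda_i\in S^2$ and
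\begin{equation}\label{Lam}
D^*(1-P_c+V)D\Lambda_i=D^*P_iq .
\end{equation}
The matrix $\mathsf M_{il}=(P_lq,D\Lambda_i)=\fh(\Lambda_i,\Lambda_l)$ is invertible. Indeed, if $\mathsf M\mu=0$, then $\mu\cdot\Lambda\in\ker\fh$ by (S2). Then \eqref{Lam} and \eqref{JL} give $J\mu\cdot\na Q=0$, which forces $\mu=0$.

Put $\gamma_i=\mathcal JD\Lambda_i$. By \eqref{FT}, $\gamma_i\in S^1$. Using $K_cV\p_lq=\p_lq$ and Parseval's formula, we find
\begin{equation}\label{gam}
J\Lambda_i=D^*\gamma_i,\qquad\Pi_0\gamma_i=0,\qquad(VK_c\gamma_i,\p_lq)=(\gamma_i,\p_lq)=\mathsf M_{il}.
\end{equation}

\section{Solitary waves in the long wave regime}

The existence and spectral analysis of waves close to the KP-I lump are not new; see \cite{G1,G2,GW}. We include a short proof of the form that we need, by the rescaling method of Friesecke and Pego \cite{FP}. Let
\[
\mu(\xi)=\frac{\xi_1^2}{\xi_1^2+\xi_2^2+\beta\xi_1^4}\ls\langle\xi\rangle^{-1}.
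\]
The function \eqref{eta} solves $\eta+\frac32\mu(\eta^2)=0$. After a change of scale, Theorems 1 and 2 of Liu and Wei \cite{LW} state the following. The operator $L=\mu^{-1}+3\eta$ has exactly one negative eigenvalue, and every smooth solution of $\p_1^2L\varphi=0$ which tends to zero at infinity is a combination of $\p_1\eta$ and $\p_2\eta$.

\begin{prop}\label{p:lump}
Let $\al>1/3$ and $c=(\sqrt{1-\eps},0)$. For small $\eps>0$ there is a stable solitary wave $Q_c$ with elevation $\eps\eta_\eps(\sqrt\eps x_1,\eps x_2)$, where $\eta_\eps\to\eta$ in $H^3$ as $\eps\to0$.
\end{prop}

\begin{proof}
By Lemma \ref{l:om}, $c_*=1$. With $q=\eps\tilde q(\sqrt\eps x_1,\eps x_2)$, the equation becomes
\begin{equation}\label{resc}
\tilde q+\cK_\eps\cN_\eps(\tilde q)=0,\qquad\cK_\eps(\xi)=-\eps K_c(\sqrt\eps\xi_1,\eps\xi_2)\ge0,\quad\cN_\eps=\eps^{-2}\cN(\eps\,\cdot).
\end{equation}

\noindent{\bf Step 1.} The limit equation.
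Let $\be\in\HH$ have components $\zeta=\p_1\Phi=1$, the others being zero. In the unscaled variables put $\lambda=c\cdot\xi/\om$ and $d=\eps+\xi_2^2/\xi_1^2+\beta\xi_1^2$. Recall that $\om^2/k^2=1+\beta k^2+O(k^4)$ is increasing. In the region where $k$ and $|\xi_2|/k$ are at most $\eps^{1/4}$, we have uniformly
\[
1-\lambda^2=(1+o(1))d,\qquad\Pi_{\operatorname{sgn}\xi_1}=\tfrac12\be\otimes\be+o(1).
\]
Outside this region, both $1-\lambda^2$ and $d$ are at least $\kappa\sqrt\eps$. By \eqref{K}, $\cK_\eps\to\cK_0=\mu\,\be\otimes\be$ uniformly in $\xi$. Also $\cN_\eps$ converges to $\cN_0=\frac12h'''(0)(\cdot,\cdot)$ in $C^2$ on bounded sets of $H^3$. Since $h(s\be)=s^2+s^3/2$, we have $\be\cdot\cN_0(s\be)=\frac32s^2$. Thus $\eta\be$ solves \eqref{resc} for $\eps=0$.

\noindent{\bf Step 2.} Existence.
The linearization $1+\cK_0\cN_0'(\eta\be)$ is a compact perturbation of the identity on $H^3$. Its kernel consists of the functions $\varphi\be$ with $\varphi+3\mu(\eta\varphi)=0$. Such $\varphi$ lie in $H^\infty$, so they are combinations of $\p_1\eta,\p_2\eta$. Equation \eqref{resc} is invariant under the maps induced by
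\[
(\zeta,\Phi)\mapsto(\zeta,-\Phi)(-x_1,x_2),\qquad(\zeta,\Phi)\mapsto(\zeta,\Phi)(x_1,-x_2).
\]
On their fixed subspace the kernel is trivial. The implicit function theorem gives solutions $\tilde q_\eps\to\eta\be$ in $H^3$. Put $V_\eps=\cN_\eps'(\tilde q_\eps)$. For a fixed large $R$ and small $\eps$, we have $|\cK_\eps(\xi)||V_\eps|_\infty\le1/2$ when $|\xi|\ge R$. On taking difference quotients of the derivatives of \eqref{resc}, the top order term is therefore absorbed at high frequencies. Hence $\tilde q_\eps\in H^\infty$.

\noindent{\bf Step 3.} Stability.
Write $Dv=(\cK_\eps^{1/2}f)(\sqrt\eps x_1,\eps x_2)$ with $f$ in the range of $\cK_\eps$. Then $\fh(v,v)$ is a positive multiple of $(\cB_\eps f,f)$, where
\[
\cB_\eps=1+\cK_\eps^{1/2}V_\eps\cK_\eps^{1/2}.
\]
This operator is the identity on the orthogonal complement of that range. It converges in norm to $\cB_0$, which equals $\mu^{1/2}L\mu^{1/2}$ on multiples of $\be$ and the identity on their complement. So $\cB_\eps$ has one eigenvalue below $-\kappa$, two near zero, and the rest of its spectrum above $\kappa$. The two small eigenvalues vanish by translation invariance. This proves (S1).

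Up to a positive factor, $\cP_1'(Q_c)$ is represented by $f_\eps=\cK_\eps^{1/2}P_1\tilde q_\eps$, which is orthogonal to $\ker\cB_\eps$. We have $f_\eps\to\sqrt2(\mu^{1/2}\eta)\be$, and hence $(\cB_\eps^{-1}f_\eps,f_\eps)\to4(L^{-1}\eta,\eta)$. The function $\eta^\tau=\tau\eta(\sqrt\tau y_1,\tau y_2)$ solves $(\mu^{-1}+\tau-1)\eta^\tau+\frac32(\eta^\tau)^2=0$. Differentiation at $\tau=1$ gives
\[
(L^{-1}\eta,\eta)=-\tfrac12\p_\tau|\eta^\tau|_2^2=-\tfrac14|\eta|_2^2<0 .
\]
Thus $\ker\cP_1'(Q_c)$ is the $\fh$-orthogonal complement of a negative vector. Since $\fh$ has only one negative direction, it is nonnegative there and vanishes only on $\ker\fh$. This proves (S2).
\end{proof}

\section{The approximate solution}

From now on the assumptions of Theorem \ref{t2} are in force. Let $u_L$ be the extension of $U_L$ to $\mathcal S$ with $\cL u_L=0$. Put $\mathcal C=\na\om(\supp\mathfrak a)$. Fix $\theta\in C_c^\infty(\R^2;[0,1])$, equal to one near $0$, such that $\mathcal C$ and the sets $c_j+\supp\theta$ are pairwise disjoint. We call a functional \emph{negligible} if it equals $J\rho+D^*g$ with $D\rho,g=O_2(t^{-\infty})$.

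\begin{prop}\label{p:app}
There are $\ub$, $\ub_j$ and $x_j$, defined for large $t$, with the following properties.
\begin{itemize}
\item[(1)] $J(\p_t\ub+\rho)=D^*(h'(D\ub)-g)$, where $D\rho,g=O_2(t^{-\infty})$.
\item[(2)] $x_j-c_jt-x_j^0\in\Sigma^1$ and $Du_L=O_\infty(t^{-1})$. The function $D\ub-\sum_jq_j(\cdot-x_j)-Du_L$ is $O_\infty(t^{-1})$, and it is $O_2(t^{\delta-1})$ for all $\delta>0$.
\item[(3)] $D\ub_j-q_j(\cdot-x_j)=O_2(t^{-1})$, and $e_{ji}=\p_i\ub_j$ satisfies
\[
J\p_te_{ji}=D^*(h''(D\ub)De_{ji}+f_{ji}),\qquad f_{ji}=O_2(t^{-2}).
\]
\end{itemize}
\end{prop}

\subsection{Slowly varying sources}

\begin{lem}\label{l:slow}
Let $|c|<c_*$ and $a\ge2$. The equation $J\p_tv=D^*((1-P_c)Dv+g)$ has a solution $v=T_cg$, linear in $g$, in each of the following cases.
\begin{itemize}
\item[(i)] If $g\in M^a$, then $Dv\in M^a$.
\item[(ii)] If $g\in S^{a,2}$, then $Dv\in S^{a,2}$.
\item[(iii)] If $g\in S^{a,1}$ and $\Pi_0g=0$, then $Dv\in S^{a-1,2}$.
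\end{itemize}
In cases (ii) and (iii), $Dv-K_cg\in S^{a+1,0}$.
\end{lem}

\begin{proof}
Put $\lambda=\pm\om-c\cdot\xi$, $G=\Pi_\pm K_c\hat g$ and $v_\pm=\Pi_\pm\widehat{Dv}$. Then $k\ls|\lambda|\ls k\langle k\rangle$ and $|\p^\gamma\lambda|\ls|\lambda|k^{-|\gamma|}$. By \eqref{J}, the equation says that $\Pi_0Dv=-\Pi_0g$ and $\p_tv_\pm=-i\lambda(v_\pm-G)$. We take
\begin{equation}\label{duh}
v_\pm=-i\lambda\,\mathcal IG=G+\mathcal I\p_tG,\qquad\mathcal IF=\int_0^\infty e^{i\lambda s}F(t+s,\xi)\,ds .
\end{equation}
Suppose that $F$ obeys bounds of the form \eqref{FT}, with a power of $t$ less than $-1$. We claim that $\mathcal IF$ obeys the same bounds multiplied by $\min(t,|\lambda|^{-1})$. Substitute $s=\sigma/|\lambda|$ before differentiating. This shows that $k^{|\gamma|}\p_\xi^\gamma\p_t^l\mathcal IF$ is a bounded combination of the integrals
\[
\int_0^\infty e^{i\lambda s}s^n\big(k^{|\gamma'|}\p_\xi^{\gamma'}\p_t^{l+n}F\big)(t+s,\xi)\,ds .
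\]
Taking absolute values gives the factor $t$, and one integration by parts gives the factor $|\lambda|^{-1}$. This proves the claim.

The second formula in \eqref{duh} now gives (i) and (ii), and the first gives (iii). Finally, in cases (ii) and (iii), $\mathcal I\p_tG$ gains the factor $\min(1,(tk)^{-1})\le(tk)^{2\delta-1}$ over $G$. It is therefore $O(t^{3\delta-a-1}k^{\delta-2}\langle k\rangle^{-m})$, with the corresponding bounds on derivatives. This proves the last assertion.
\end{proof}

\subsection{Oscillating sources}
For $x/t$ near $\mathcal C$ put
\[
\Xi=(\na\om)^{-1}(x/t),\qquad\Theta=x\cdot\Xi-t\om(\Xi).
\]
Then $\na\Theta=\Xi$, $\p_t\Theta=-\om(\Xi)$ and $\na^2\Theta=t^{-1}(\na^2\om(\Xi))^{-1}$. Let $W^a$ be the class of real functions $F(t,x,\Theta)$ whose profile $F(t,x,\vartheta)$ has three properties: it is $2\pi$-periodic with mean zero in $\vartheta$, it is supported in $x/t\in\mathcal C$, and each of its $\vartheta$-derivatives is bounded in $M^a$. We always work with the profiles. The Fourier modes $e^{\pm i\vartheta}$ form the \emph{first harmonic}, and the remaining modes the \emph{higher harmonics}.

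By stationary phase and Borel summation, $u_L=u^1+O_2(t^{-\infty})$, where $u^1\in W^1$ has only a first harmonic. Moreover $Du^1$ is $O_\infty(t^{-1})$ and $O_2(1)$.

We view $\cL$ as a differential operator in $(t,x)$ whose coefficients map $\mathbb U=\R\times H^1(-1,0)$ to $\mathbb U^*$. An element of $\mathbb U^*$ has the form $v\mapsto R_1\zeta_v+R_2\psi_v+\int R_3\p_z\Phi_v\,dz$. A function with values in $\mathbb U^*$ thus equals $J(R_2,0)+D^*(R_1,0,0,R_3)$, and it is negligible if it is $O_2(t^{-\infty})$. In particular, $\cL u^1$ is negligible.

\begin{lem}\label{l:osc}
Let $g\in W^a$. If $g$ has no first harmonic, there is $v\in W^a$ such that $\cL v+D^*g$ is negligible. If $g$ has only a first harmonic and $a\ge3$, the same holds for some $v\in W^{a-1}$ which has only a first harmonic.
\end{lem}

\begin{proof}
By iteration and Borel summation, it suffices to solve $\cL v=e^{im\Theta}R$ with an error of order $a+1$, for $m\ge1$ and $R\in M^a$ supported in $x/t\in\mathcal C$. Up to terms which gain one order, $\cL(e^{im\Theta}F)=e^{im\Theta}\cL_mF$. Here
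\[
\cL_m=D^*\big((1-\tau_m)\Pi_++(1+\tau_m)\Pi_-+\Pi_0\big)D\big|_{\xi=m\Xi},\qquad\tau_m=\frac{m\om(\Xi)}{\om(m\Xi)} .
\]
For $m\ge2$ we have $|1-\tau_m|\ge\kappa$, by \eqref{nonres} and because $\tau_m\to0$. So $\cL_m^{-1}$ and its derivatives grow at most polynomially in $m$. We take $F=\cL_m^{-1}R$ and sum over the harmonics.

For $m=1$, write $R=\cL_1F+\varrho\,(D^*Dr_+)(\Xi)$ with $F,\varrho\in M^a$ and $\varrho$ scalar. The first part is solved by $e^{i\Theta}F$. For the second we take $v=r_+(-i\na)(e^{i\Theta}b)$, with $b\in M^{a-1}$ scalar and $r_+$ cut off near $\supp\mathfrak a$. By \eqref{J},
\[
\cL v=(D^*Dr_+\om^{-1})(-i\na)\,\big(\om(-i\na)-i\p_t\big)(e^{i\Theta}b).
\]
The usual expansion of a smooth multiplier on a WKB state shows that $v$ is a first harmonic of order $a-1$, modulo $O_2(t^{-\infty})$. Since $\operatorname{tr}(\na^2\om\,\na^2\Theta)=2/t$, it also gives
\[
\big(\om(-i\na)-i\p_t\big)(e^{i\Theta}b)=-ie^{i\Theta}\Big(\p_t+\frac xt\cdot\na+\frac1t\Big)b+\text{terms of order }a+1 .
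\]
It remains to choose $b(t,tw)=-it^{-1}\int_t^\infty s\,(\om(\Xi)\varrho)(s,sw)\,ds$. This belongs to $M^{a-1}$ because $a\ge3$.
\end{proof}

\subsection{Proof of Proposition \ref{p:app}}
We consider functions
\[
u=\sum_{j=1}^Nu_j(t,x-x_j(t))+u_0+u_*
\]
such that
\begin{equation}\label{ans}
x_j-c_jt-x_j^0\in\Sigma^1,\quad Du_j-q_j\in S^{2,2},\quad Du_0\in M^2,\quad u_*-u^1\in W^2 .
\end{equation}
They come with functions $\ell_j,\ell_0,\ell_*$ for which
\begin{equation}\label{ell}
D^*(1-P_{\dot x_j})Du_j-J\p_tu_j=D^*\ell_j,\qquad\cL u_0=D^*\ell_0,
\end{equation}
and $\cL u_*-D^*\ell_*$ is negligible. The left side of the first equation is $\cL$ applied to the $j$-th term of $u$, written in the variable $y=x-x_j$.

Put $\theta_j=\theta((x-x_j)/t)$ and $\theta_0=1-\sum_j\theta_j$. The function $\theta_0\cN(Du)$ has a periodic profile in $\Theta$. Split it into its mean $n_0$ and the rest $n_*$, and set
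\[
g_j=\ell_j+\theta_j\cN(Du),\qquad g_0=\ell_0+n_0,\qquad g_*=\ell_*+n_* ,
\]
where $g_j$ is written in the variable $y$. The residual $D^*h'(Du)-J\p_tu$ equals $D^*(\sum_jg_j(\cdot-x_j)+g_0+g_*)$ plus a negligible term. We say that $u$ has \emph{level} $a$ if
\[
g_j\in S^{a,2},\quad g_0\in M^a,\quad g_*\in W^a,\quad\text{and the first harmonic of $g_*$ is in }W^{a+1}.
\]

By \eqref{incl}, $Du-Du^1$ obeys the bounds of $M^2$ on $\supp\theta_0$. So does $\bb_j=Du-Du_j$ on $\supp\theta_j$. We start from $u_j=Q_j$, $x_j=c_jt+x_j^0$, $u_0=0$ and $u_*=u^1$, with $\ell_j=-\cN(q_j)$ and $\ell_0=\ell_*=0$. Then
\begin{equation}\label{first}
g_j=\theta_j\cN(q_j+\bb_j)-\cN(q_j)\in S^{2,2}.
\end{equation}
A quadratic expression in $u^1$ has no first harmonic, so this $u$ has level $2$. Steps 1--3 pass from level $a\ge2$ to level $a+1$.

\smallskip
\noindent{\bf Step 1.} The mean flow and the higher harmonics.
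Add $T_0g_0$ to $u_0$. Add to $u_*$ the correction given by Lemma \ref{l:osc} for the higher harmonics of $g_*$. Subtract these sources from $\ell_0$ and $\ell_*$. The change of $Du$ has order $a$, and $Du$ has order $1$ on $\supp\theta_0$. Hence now $g_0\in M^{a+1}$ and $g_*\in W^{a+1}$. Each $g_j$ changes by an element of $S^{0,2}\cdot S^{a,0}$, so it stays in $S^{a,2}$.

\smallskip
\noindent{\bf Step 2.} The first harmonic.
Remove the first harmonic of $g_*$ in the same way. The correction $v\in W^a$ has only a first harmonic. It changes $\cN(Du)$ by $\cN''(0)(Du^1,Dv)$, plus terms of order $a+2$. This product has order $a+1$ and no first harmonic. Thus $g_0$ and $g_*$ satisfy the conditions of level $a+1$, and the $g_j$ are unchanged.

\smallskip
\noindent{\bf Step 3.} The solitary waves.
We treat one $j$ at a time, and omit it from $q,V,c,\Lambda,\gamma,\mathsf M$. Clearly $(g_j,\na q)\in\Sigma^a$. When $a=2$ we need one more power. In that case $g_j$ still has the form \eqref{first}. Since $V$ is symmetric, we have modulo $\Sigma^4$
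\[
(g_j,\p_lq)\equiv(\theta_jV\bb_j,\p_lq)=(\theta_j\bb_j,\p_l\cN(q))=-(\p_l(\theta_j\bb_j),\cN(q))\in\Sigma^3 .
\]
In all cases we may therefore integrate twice from infinity to solve
\[
\mathsf M\ddot\pi=(g_j,\na q),\qquad\pi\in\Sigma^{a-2}\cap\Sigma^1 .
\]
By \eqref{gam}, $g'=g_j-\ddot\pi\cdot VK_c\gamma\in S^{a,2}$ is orthogonal to $\na q$. Let $v'$ be given by Proposition \ref{p:ell} for the source $g'$. Then $f=g'+VDv'\in S^{a,2}$ solves $f-VK_cf=g'$. We replace $x_j$ by $x_j+\pi$ and $u_j$ by $u_j+w$, where
\[
w=\dot\pi\cdot\Lambda+v,\qquad v=T_c(f-\ddot\pi\cdot\gamma).
\]
By Lemma \ref{l:slow}, $Dw\in S^{a-1,2}\cap S^{2,2}$, so \eqref{ans} is preserved. By \eqref{Lam} and \eqref{gam}, equation \eqref{ell} is preserved if we add to $\ell_j$ the function
\[
-\dot\pi\cdot VD\Lambda-f-P_{\dot\pi}(Du_j-q)-P_{\dot x_j+\dot\pi-c}Dw .
\]
Its last two terms lie in $S^{a+1,2}$.

In the variable $y$, the cutoff $\theta_j$ is unchanged, and $\bb_j$ changes by an element of $M^{a+1}$. The functions $Du_j-q$, $\theta_j\bb_j$, $Dw$ and $(1-\theta_j)V$ all lie in $S^{2,0}$. By Taylor's formula, $\theta_j\cN(Du)$ therefore changes by $VDw$ modulo $S^{a+1,2}$. Using the last assertion of Lemma \ref{l:slow}, we find that modulo $S^{a+1,2}$ the new $g_j$ is
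\[
g_j-f+VDv\equiv g_j-f+VK_c(f-\ddot\pi\cdot\gamma)=0 .
\]

In any region $|x-x_j|\ge\kappa t$, both the translation and the addition of $w$ change $Du$ by an element of $M^{a+1}$. The cutoff $\theta_0$ changes by terms of size $\pi/t$, in a region where $\cN(Du)$ has order $4$. So $g_0$ and $g_*$ change by terms of order $a+2$, and the other $g_l$ by elements of $S^{a+1,2}$. Once all $j$ have been treated, $u$ has level $a+1$.

\smallskip
\noindent{\bf Step 4.} Summation.
Let $u^{(a)}$ be the approximation of level $a$. We have $D(u^{(a+1)}-u^{(a)})=O_2(t^{2-a+\delta})$. Cut these differences off to $t\ge T_a$, with $T_a\to\infty$ fast enough, and sum them. We obtain $\ub$ with $D(\ub-u^{(a)})=O_2(t^{3-a})$ for all $a\ge5$. This and \eqref{ans} give (2), with $x_j$ taken at level $5$.

For each $a$, the residual of $\ub$ can be written as $J\rho_a+D^*\tilde g_a$ with $D\rho_a,\tilde g_a=O_2(t^{3-a})$. By \eqref{J}, it also equals $J\rho+D^*g$, where
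\[
g=\Pi_0\tilde g_a,\qquad D\rho=(\Pi_++\Pi_-)D\rho_a-i\om(\Pi_+-\Pi_-)\tilde g_a .
\]
This is the unique representation with $g=\Pi_0g$ and $\Pi_0D\rho=0$. It is thus independent of $a$, which proves (1).

Finally, let $u=u^{(5)}$ and $\ub_j=u_j(t,x-x_j)$. By \eqref{ell}, $J\p_t\ub_j=D^*(D\ub_j+\theta_j\cN(Du)-g_j)$. Applying $\p_i$, we get the equation in (3) with
\[
f_{ji}=(\p_i\theta_j)\cN(Du)+\cN'(Du)\big(\theta_j\p_i\bb_j-(1-\theta_j)\p_iD\ub_j\big)+O_2(t^{-2}).
\]
The first term is $O_2(t^{\delta-4})$. In the second, $\cN'(Du)=O_2(1)$ and the other factor is $O_\infty(t^{\delta-3})$. This proves (3). \qed

\section{Large time estimates for the linearized system}

\subsection{The linearized system}
We introduce a derivative which follows each solitary wave:
\[
\chi=\sum_jc_j\,\theta(x/t-c_j),\qquad\p_\chi=\p_t+\chi\cdot\na,\qquad Z=\p_t+L_\chi .
\]
Then $\sup|\chi|<c_*$ and $\p_{t,x}\chi=O_\infty(t^{-1})$. A direct computation gives $DZ=(\p_\chi+B)D$, where $B=O_\infty(t^{-1})$ acts pointwise on $\HH$. By \eqref{JL},
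\[
\tfrac d{dt}\langle Jv,v'\rangle=\langle JZv,v'\rangle+\langle Jv,Zv'\rangle
\]
for time-dependent test functions $v'$. Consequently, with $B'=\na\cdot\chi-B^T=O_\infty(t^{-1})$,
\begin{equation}\label{comm}
Jv=D^*f\quad\Longrightarrow\quad JZv=D^*(\p_\chi+B')f .
\end{equation}

Put $A=h''(D\ub)-P_\chi$. We have $\p_\chi[q_j(x-x_j)]=(\chi-\dot x_j)\cdot\na q_j=O_\infty(t^{-1})$. Proposition \ref{p:app} therefore gives
\begin{equation}\label{A}
A=O_\infty(1),\qquad A-A^0=O_\infty(t^{-1}),\qquad\p_\chi A=O_\infty(t^{-1}).
\end{equation}
Write $l$ for the pair $(j,i)$. Then $JZe_l=D^*(ADe_l+f_l)$. Moreover $ADe_l$ differs by $O_2(t^{-1})$ from a translate of $(h''(q_j)-P_{c_j})\p_iq_j$, which is annihilated by $D^*$. Hence
\begin{equation}\label{ker}
|(ADe_l,Dv)|\ls t^{-1}\|v\| .
\end{equation}
Choose $\varphi_{ji}^0\in C_c^\infty(\R^2)$ with $(\p_{i'}\zeta_{Q_j},\varphi^0_{ji})=\delta_{ii'}$, and set $\varphi_l=\varphi^0_{ji}(x-c_jt-x_j^0)$. For large $t$ we have $\p_\chi\varphi_l=0$. The matrix $(\zeta_{e_{l'}},\varphi_l)$ tends to the identity.

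\begin{lem}\label{l:coer}
If $t$ is large and $(\zeta_v,\varphi_l)=0$ for all $l$, then
\[
(ADv,Dv)\ge\kappa\|v\|^2-C\sum_{j,i}(P_iD\ub_j,Dv)^2 .
\]
\end{lem}

\begin{proof}
Otherwise there are $t_m\to\infty$ and unit vectors $v_m$, satisfying the constraints, such that $(P_iD\ub_j,Dv_m)\to0$ and $\limsup(A^0Dv_m,Dv_m)\le0$. Along a subsequence, $v_m(\cdot+x_j)\rightharpoonup v^j$. The limits satisfy $\cP'(Q_j)v^j=0$ and $(\zeta_{v^j},\varphi^0_{ji})=0$. By (S1) and (S2), $\fh_j(v^j,v^j)>0$ unless $v^j=0$.

Put $r_m=v_m-\sum_jv^j(\cdot-x_j)$. The coefficient $A^0(\cdot+x_j)$ converges boundedly and locally uniformly to $h''(q_j)-P_{c_j}$. Therefore
\[
(A^0Dv_m,Dv_m)=\sum_j\fh_j(v^j,v^j)+(A^0Dr_m,Dr_m)+o(1).
\]
Lemma \ref{l:gard}(ii) applies to $r_m$. It follows that all $v^j$ vanish and $r_m\to0$, which is a contradiction.
\end{proof}

\subsection{Polynomial growth}
All solutions below are smooth in time with values in every $X^s$.

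\begin{lem}\label{l:en}
Let $\mathcal A(t,x)$ be symmetric, with $|\mathcal A|_\infty+t|\p_\chi\mathcal A|_\infty\le C$. If $J(Zv-\sigma)=D^*(\mathcal ADv+G)$, then $E=\frac12(\mathcal ADv,Dv)+(G,Dv)$ satisfies
\[
\big|\dot E-(\mathcal ADv+G,D\sigma)\big|\ls t^{-1}\|v\|^2+[G]_1\|v\| .
\]
\end{lem}

\begin{proof}
By \eqref{skew}, $(\mathcal ADv+G,(\p_\chi+B)Dv-D\sigma)=0$. We apply the identity $\frac d{dt}\int F=\int(\p_\chi F+F\,\na\cdot\chi)$ to the density of $E$. The terms containing $\p_\chi Dv$ are given by the preceding relation. All other terms contain $B$, $\na\cdot\chi$, $\p_\chi\mathcal A$ or $\p_\chi G$.
\end{proof}

\begin{prop}\label{p:lin}
There are $T_1$ and $C$ with the following property. Let $T_1\le t_0\le\tau$. On $[t_0,\tau]$, let $\tilde A$ be symmetric, with $\tilde A-A$ and its first derivatives bounded pointwise by $t^{-2}$. Suppose that
\[
J(Zw-\rho)=D^*(\tilde ADw+g)
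\]
for some sources $\rho,g$, and put $r=\|\rho\|+[g]_1$. Then
\[
\|w(t_0)\|\le C\tau^C\|w(\tau)\|+C\sup_{t_0\le t\le\tau}t^Cr(t).
\]
\end{prop}

\begin{proof}
Write $w=v+\sum_l\mu_le_l$ with $(\zeta_v,\varphi_l)=0$. A change of velocity produces a linear drift of position, so we measure $w$ by
\[
\mathsf n=\|v\|+t^{-1}|\mu|,\qquad\mathsf n\ls\|w\|\ls t\,\mathsf n .
\]
Let $\tilde f_l=f_l+(A-\tilde A)De_l$, so that $[\tilde f_l]_1\ls t^{-2}$. Then
\begin{equation}\label{v}
J(Zv+\dot\mu\cdot e-\rho)=D^*(\tilde ADv+G),\qquad G=g-\mu\cdot\tilde f .
\end{equation}

\noindent$\bullet$ {\bf The estimate of $\mu$.}
Since $\p_\chi\varphi_l=0$, we have $(\zeta_{Zv},\varphi_l)=0$. Testing \eqref{v} with $(0,\varphi_l)$ gives $|\dot\mu|\ls\mathsf n+r$. Hence $[G]_1\ls t^{-1}\mathsf n+r$.

\noindent$\bullet$ {\bf The estimate of the energy.}
Let $E$ be the functional of Lemma \ref{l:en} for \eqref{v}, with $\sigma=\rho-\dot\mu\cdot e$. That lemma and \eqref{ker} give $|\dot E|\ls t^{-1}\mathsf n^2+tr^2$.

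\noindent$\bullet$ {\bf The estimate of the momenta.}
Put $p_l=(P_iD\ub_j,Dw)$ and $\tilde H=\tilde A+P_\chi$. We have
\begin{gather*}
Je_l=-D^*P_iD\ub_j,\qquad J\p_te_l=D^*(\tilde HDe_l+\tilde f_l),\\
J(\p_tw-\rho)=D^*(\tilde HDw+g).
\end{gather*}
The first two identities give $(P_iD\p_t\ub_j,Dw)=-(\tilde HDe_l+\tilde f_l,Dw)$. The first and the third, with \eqref{skew}, give $(P_iD\ub_j,D(\p_tw-\rho))=(\tilde HDw+g,De_l)$. The terms with $\tilde H$ cancel, so
\[
|\dot p_l|\ls|(\tilde f_l,Dw)|+r\ls t^{-1}\mathsf n+r .
\]
Also $(P_iD\ub_j,De_{l'})=O(t^{-1})$, because $(P_iq_j,\na q_j)=0$ and different waves are at distance at least $\kappa t$. Thus $p_l=(P_iD\ub_j,Dv)+O(t^{-1}|\mu|)$.

Now let $\mathcal E=E+C_1|p|^2+C_2t^{-2}|\mu|^2$, and choose $C_1$, $C_2$ and $T_1$ large, in this order. By Lemma \ref{l:coer},
\[
\kappa\,\mathsf n^2-Cr^2\le\mathcal E\le C(\mathsf n^2+r^2).
\]
The three estimates give $|\dot{\mathcal E}|\le Ct^{-1}\mathcal E+C'tr^2$. We conclude by Gronwall's inequality, backwards from $\tau$.
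\end{proof}

\section{Global existence for the water-wave system}

We use the following local theory, due to Alazard, Burq and Zuily \cite{ABZ} and to de Poyferr\'e and Nguyen \cite[Theorem 1.2]{PN}. For data in $H^\infty\times H^\infty$ with $\inf\zeta>-1$, system \eqref{WW} has a unique local solution in this class. It can be continued as long as $|\zeta|_{W^{3,\infty}}+|\na\psi|_{W^{2,\infty}}$ stays bounded and $1+\zeta$ stays bounded away from zero. The system is reversible, so this also holds backwards in time.

In this section $\nu(t)$ denotes functions which are $O(t^{-a})$ for every $a$. They may depend on the order $n$ of differentiation, but not on the integer $m$ or on the time $T$ introduced below.

\smallskip
\noindent{\bf Proof of Theorem \ref{t2}.}

\noindent{\bf Step 1.} The final data.
For a large integer $m$, let $u=u^m$ solve \eqref{eq} with the following data at $t=m$. The elevation is $\zeta_{\ub}(m)$. The trace $\psi\in H^\infty$ is obtained from $\psi_{\ub}(m)$ by removing a ball of frequencies, of radius at most one, so small that $|\na(\psi-\psi_{\ub})|_2\le e^{-m}$. The difference $w=u-\ub$ satisfies
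\begin{equation}\label{w}
J(\p_tw-\rho)=D^*\big(h'(D\ub+Dw)-h'(D\ub)+g\big).
\end{equation}

We claim that $[Dw(m)]_n\le\nu(m)$ for every $n$. We show by induction on $l$ that $D\p_t^lw(m)$ is $O(m^{-\infty})$ in every $H^s$. Its $\Pi_\pm$ components depend only on the traces. They are small by the choice of the data if $l=0$, and by \eqref{J} and $\p_t^{l-1}$ of \eqref{w} if $l\ge1$. The remaining component is $D(0,\varphi)$ with $\varphi|_{z=0}=0$. Testing $\p_t^l$ of \eqref{w} with functions of this form gives a coercive elliptic problem for $\varphi$. Its operator is the flattened Laplacian of $\zeta_{\ub}(m)$, and its source has already been estimated. Tangential elliptic regularity proves the claim.

Fix $T$ large. Let $[t_0,m]\subset[T,m]$ be an interval on which $u$ exists and
\begin{equation}\label{boot}
[Dw]_5\le t^{-3}.
\end{equation}
We shall prove by induction on $n$ that
\begin{equation}\label{goal}
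[Dw]_n\le\nu(t)\quad\text{on }[t_0,m].
\end{equation}

\noindent{\bf Step 2.} Lower order estimate.
Equation \eqref{w} has the form required in Proposition \ref{p:lin}, with $\tilde A=\int_0^1h''(D\ub+\sigma Dw)\,d\sigma-P_\chi$. The assumption on $\tilde A$ follows from \eqref{boot} when $T$ is large. This gives \eqref{goal} for $n=0$.

\smallskip
\noindent{\bf Step 3.} High order estimate.
Let $n\ge1$, and assume \eqref{goal} for $n-1$. All derivatives of $Dw$ of order at most $(n+1)/2$ are then $O(t^{-3})$ pointwise. This follows from \eqref{boot} if $n\le6$, and from the induction hypothesis if $n\ge7$.

Write \eqref{w} as $J(Zw-\rho)=D^*F$, with $F=ADw+R(t,x,Dw)+g$. Here $R$ vanishes to second order at $Dw=0$ and has bounded derivatives. Put $w_l=Z^lw$, $F_l=(\p_\chi+B')^lF$ and $\mathcal A=h''(Du)-P_\chi$. By \eqref{comm},
\begin{equation}\label{wl}
J(w_{l+1}-Z^l\rho)=D^*F_l .
\end{equation}
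By \eqref{A} and the chain rule, $G_n=F_n-\mathcal ADw_n$ is a sum of three kinds of terms:
\begin{itemize}
\item terms $O_\infty(t^{-1})\,\p_\chi^lDw$ with $l\le n-1$;
\item terms with at least two factors $\p_\chi^lDw$, each with $l\le n-1$, and of total order at most $n$;
\item terms coming from $g$.
\end{itemize}
After one more differentiation, every factor but one has order at most $(n+1)/2$. Hence
\[
|G_n|_2\le\nu,\qquad[G_n]_1\ls t^{-1}[Dw]_n+\nu .
\]
By Lemma \ref{l:en}, the functional $E_n=\frac12(\mathcal ADw_n,Dw_n)+(G_n,Dw_n)$ satisfies
\begin{equation}\label{En}
|\dot E_n|\ls t^{-1}[Dw]_n^2+\nu .
\end{equation}

It remains to show that $E_n$ controls all derivatives of order $n$. Since $|\mathcal A-A^0|_\infty\ls t^{-1}$, Lemma \ref{l:gard}(i) holds for $\mathcal A$, with $T$ independent of $n$. Let $l+|\gamma|=n$, where $\p^\gamma=\p_i\p^{\gamma'}$ is a spatial derivative. Apply $\p^\gamma$ to \eqref{wl}, and use $J\p_i=-D^*P_iD$. This gives
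\[
D^*\big(\mathcal AD\p^\gamma w_l+P_iD\p^{\gamma'}w_{l+1}+R'\big)=0,\qquad|R'|_2\ls[Dw]_{n-1}+\nu\ls\nu .
\]
We test with $\p^\gamma w_l$. Since $\na\zeta$ is a component of $D$, we have $|\zeta_{\p^\gamma w_l}|_2\ls[Dw]_{n-1}$. Lemma \ref{l:gard}(i) then gives $\|\p^\gamma w_l\|\ls\|\p^{\gamma'}w_{l+1}\|+\nu$. Iterating, we get
\[
[Dw]_n\ls\|w_n\|+\nu .
\]
Next, test \eqref{wl} for $l=n-1$ with $(0,\varphi(x))$. This gives $|\zeta_{w_n}|_{H^{-1}}\le\nu$, and so $|\zeta_{w_n}|_2^2\le\nu\|w_n\|$. One more application of Lemma \ref{l:gard}(i) yields $[Dw]_n^2\le CE_n+\nu$.

Together with \eqref{En}, this gives $|\dot E_n|\le C_nt^{-1}E_n+\nu$. Therefore
\[
E_n(t)\le(m/t)^{C_n}\nu(m)+\int_t^m(s/t)^{C_n}\nu(s)\,ds .
\]
The right side decays faster than any power of $t$, uniformly in $m\ge t$. This proves \eqref{goal}.

\smallskip
\noindent{\bf Step 4.} Passage to the limit.
Choose $T$ so large that \eqref{goal} for $n=5$ implies $[Dw]_5\le t^{-3}/2$. By continuity and the continuation criterion, for all large $m$ the solution $u^m$ exists on $[T,m]$ and satisfies \eqref{goal} there for every $n$.

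The difference $u^{m+1}-u^m$ solves the equation of Proposition \ref{p:lin} with $\rho=g=0$ and with an averaged Hessian as coefficient. Hence $\|u^{m+1}-u^m\|\le Cm^C\nu(m)$ on $[T,m]$, which is summable in $m$. By interpolation with \eqref{goal}, $u^m$ converges in $C^l([T,T'];X^s)$ for all $l,s,T'$. The limit $u$ solves \eqref{eq}, and
\[
D(u-\ub)=O_2(t^{-\infty}).
\]
After a function of time is added to $\psi_u$, the pair $U=(\zeta_u,\psi_u)$ solves \eqref{WW}. Estimate \eqref{main} follows from Proposition \ref{p:app}(2) and the trace theorem. \qed

\smallskip
\noindent{\bf Proof of Theorem \ref{t1}.}
The waves $Q_{c_j}$ are stable by Proposition \ref{p:lump} and rotation invariance. By Lemma \ref{l:om} below, $\na\om$ is a diffeomorphism from $\R^2\setminus\{0\}$ onto the exterior of the closed unit disc, and $\om(m\xi)>m\om(\xi)$ for $m\ge2$. Since $|c_j|<1$, every linear wave satisfies the assumptions of Theorem \ref{t2}. \qed

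\section{Appendix. The dispersion relation}

\begin{lem}\label{l:om}
Let $\al\ge1/3$, and regard $\om$ as a function of $k=|\xi|>0$. Then $\om/k$ increases strictly from $1$ to $\infty$, and $\om''>0$.
\end{lem}

\begin{proof}
Put $\sigma=k/\sinh2k$ and $b=\al k^2/(1+\al k^2)$. Then
\[
\ell:=\frac{k\om'}\om=\frac12+\sigma+b,\qquad
\frac{k^2\om''}\om=\ell(\ell-1)+k\ell'=\ell(\ell-1)+k\sigma'+2b(1-b).
\]
We must show that $\ell>1$ and that the second expression is positive. For fixed $k$, both expressions increase with $b$, the derivative of the second being $2\sigma+2(1-b)$. It therefore suffices to take $\al=1/3$. Since $\ell(0^+)=1$, it is then enough to show that $\ell'>0$.

With $x=2k$, this inequality reads
\[
48x\sinh^2x>(12+x^2)^2(x\cosh x-\sinh x).
\]
For $n\ge1$, the coefficient of $x^{2n+1}/(2n)!$ is $24\cdot4^n$ on the left. On the right it is
\[
\frac{288n}{2n+1}+96n(n-1)+2n(2n-1)(2n-2)(2n-4).
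\]
For $n=1$ both equal $96$. For $n=2,3$ the coefficients on the right are less than $308$ and $940$, while those on the left are $384$ and $1536$. For $n\ge4$ the coefficient on the right is at most $144+96n^2+16n^4<24\cdot4^n$.
\end{proof}

\end{document}
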